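\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[centering,margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\beq{\begin{equation}}
\def\eeq{\end{equation}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\longra{\longrightarrow}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Lbb{\mathbb L}
\def\Ac{\mathcal A}
\def\Bc{\mathcal B}
\def\Cc{\mathcal C}
\def\Hc{\mathcal H}
\def\Oc{\mathcal O}
\def\Pc{\mathcal P}
\def\Rc{\mathcal R}
\def\Sc{\mathcal S}
\def\Tc{\mathcal T}
\def\Yc{\mathcal Y}
\def\g{\mathfrak g}
\def\bgt{\mathfrak b}
\def\la{\lambda}
\def\cl{\mathrm{cl}}
\def\Sred{\Sc^{\mathrm{red}}}
\def\Tr{\operatorname{Tr}}
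\def\wt{\operatorname{wt}}
\def\hgt{\operatorname{ht}}
\def\Loc{\operatorname{Loc}}
\def\flip{\operatorname{flip}}

\begin{document}

\title[Skein algebras and cluster quantization]{Skein algebras and the cluster quantization \\ of character varieties in all Dynkin types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The moduli space of $G$-local systems on a punctured surface has two standard quantizations. One is the skein algebra, built from finite-dimensional representations of $U_q(\g)$. The other is the cluster quantization of Fock, Goncharov, and Shen, which underlies the theory of positive representations. We prove that for generic $q$ and every simple adjoint group $G$ the two are isomorphic, equivariantly for the mapping class group. Surfaces with special boundary points are included; for closed surfaces with a single puncture we obtain an embedding. It follows that the cluster realization of the quantum group is onto the Weyl group invariants in every Dynkin type, and that quantum theta functions give positive bases of simply-laced skein algebras.
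\end{abstract}

\maketitle

\section{Introduction}

The variety of $SL_2$-local systems on a punctured surface $\Sigma$ was quantized in the 1990s in two different ways. The first is the Kauffman bracket skein algebra, see~\cite{Tur91,BFK99}, which is spanned by links in the thickened surface. The second is the quantum Teichm\"uller theory of Chekhov, Fock, and Kashaev~\cite{CF99,Kas98}. It assigns a quantum torus to each ideal triangulation of $\Sigma$, and relates these tori by quantum dilogarithms. Bonahon and Wong~\cite{BW11} connected the two constructions by the \emph{quantum trace}, an embedding of the skein algebra into each of the quantum tori which is compatible with flips. The resulting relation between skein and cluster algebras in rank~1 is now well understood, see~\cite{Mul16,MQ23}.

Both quantizations have since been extended to an arbitrary simple group $G$. The skein algebra $\Sc(\Sigma)$ is spanned by ribbon graphs colored by finite-dimensional $U_q(\g)$-modules. It coincides with the quantum moduli algebra of~\cite{AGS96,BR95}, and is computed by factorization homology~\cite{BBJ18,Coo23}. On the other side, Fock, Goncharov, and Shen~\cite{FG06a,FG09,GS19} constructed a quantum cluster variety for each pair $(G,\Sigma)$. Its algebra $\Lbb_\Sigma$ of universally Laurent elements carries one action of the Weyl group $W$ for each of the $n$ punctures, and in~\cite{GS19} the quantized character variety is defined as the algebra of invariants $\Lbb_\Sigma^{W^n}$.

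The two algebras have complementary virtues. The skein algebra is functorial in the surface and is expressed directly through the quantum group. The cluster algebra has canonical bases and representations in Hilbert spaces. In particular, it governs the positive representations $\Pc_\la$ of Frenkel and Ip~\cite{FI14}, through the cluster realization of $U_q(\g)$ found in~\cite{SS19,Ip18,GS19}. In~\cite{SS17}, Schrader and Shapiro study $\Pc_\la\otimes\Pc_\mu$ in type $A$ by identifying the Casimirs with quantized monodromies around a loop, and find that the multiplicity spaces are representations of the quantum torus of the thrice-punctured sphere. One expects all of this to be part of a single statement: every quantum Wilson graph is an element of the cluster algebra, and these elements exhaust $\Lbb_\Sigma^{W^n}$. See~\cite{CGT15,JLSS21,IOS23} for various forms of this problem.

For $SL_n$, quantum traces were constructed by Douglas and Kim~\cite{Dou24,Kim20} when $n=3$, and by L\^e and Yu~\cite{LY23} in general; see also~\cite{CS23}. The relation to cluster algebras in type $A$ is studied further in~\cite{IY23,HW25}. For general $G$, the theory at $q=1$ was developed by Ishibashi, Oya, and Shen~\cite{IO23,IOS23,She22a}. At the quantum level, Shen~\cite{She22b} computed $\Lbb_\Sigma^W$ for the once-punctured bigon in the simply-laced types. To the best of our knowledge, for general $G$ and $\Sigma$ neither the existence of a quantum trace nor the description of its image has been available.

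To see what is involved, let us recall the argument in rank~1, in the form given to it in~\cite{Le18,CL22}. One cuts $\Sigma$ into ideal triangles, and assigns an explicit triangular $2\times2$ matrix to the arc around each corner. One then checks the skein relations in a triangle, and the compatibility with the flip, by direct calculation. For $SL_n$ the corner matrices are sums over paths in a planar network. For a general group there is no such network, and no convenient presentation of the skein relations. The flip is also far more complicated: in type $E_8$, the usual sequence consists of 1800 mutations.

Our argument avoids these calculations, and has three steps. The starting point is the homomorphism from the quantum Borel subalgebra to the cluster algebra which Goncharov and Shen attach to a corner of a surface. In the first step we show that the three corner homomorphisms of a triangle come from one homomorphism of its skein algebra. We construct this homomorphism from a single corner, by a quantum Gauss decomposition. To identify it on the other two corners we use, for each Chevalley generator, a cluster chart in which that generator is a monomial. This leaves some unknown scalars, which are removed by averaging over the symmetries of the triangle.

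In the second step we glue the triangles. The skein algebras of the quadrilateral and of the once-punctured bigon are generated by corner arcs. This one fact gives invariance under flips, the Laurent property in all cluster charts, and invariance under the Weyl groups.

In the third step we determine the image. We filter both algebras by their degree along the edges of a triangulation, and compare the filtered pieces with their classical limits. If $\Sigma$ has boundary, these pieces are infinite-dimensional on the cluster side. We cut them down to finite size by attaching a triangle to each boundary interval and imposing the Laurent property on the larger surface.

We denote by $\Sred(\Sigma)$ the reduced stated skein algebra of Definition~\ref{def-red}. If $\Sigma$ has no boundary, it is the usual skein algebra. The parameter $q=e^\hbar$ is formal. The main result of the paper is the following.

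\begin{theorem}
\label{thm-main}
Let $G$ be a simple group of adjoint type, and $\Sigma$ a decorated surface with $n\ge0$ punctures. There is an injective, mapping class group equivariant algebra homomorphism $\Tr\colon\Sred(\Sigma)\to\Lbb_\Sigma$, which at $q=1$ is the evaluation of Wilson graphs on local systems. Unless $\Sigma$ is a closed surface with a single puncture, it is an isomorphism
$$
\Tr\colon\ \Sred(\Sigma)\ \stackrel{\sim}{\longra}\ \Lbb_\Sigma^{W^n}.
$$
\end{theorem}

We give three applications. First, the cluster realization of the Drinfeld double of $U_q(\bgt)$ is onto the Weyl group invariants for every simple $\g$. Second, a puncture can be filled in the cluster quantization for every $G$, which was recently done for $PGL_2$ in~\cite{LSS26}. Third, in the simply-laced types the quantum theta functions of~\cite{DM21} give mapping class group invariant bases of skein algebras with positive structure constants. Our results leave several questions open.

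\begin{itemize}
\item \emph{Integral forms and roots of unity.} The theorem holds for every transcendental value of $q$, see Remark~\ref{rmk-q}. We do not treat integral forms over $\Z[q^{\pm1/2}]$. They would be needed to compare the two theories at roots of unity.

\item \emph{Surfaces with one puncture.} On a closed surface with one puncture, the Weyl group action is not given by the cluster construction of~\cite{GS19}. We prove that $\Tr$ is injective in this case, but do not describe its image.

\item \emph{Multiplicity spaces of positive representations.} By Theorem~\ref{thm-main}, the $W^3$-invariant universally Laurent operators on the multiplicity spaces of~\cite{SS17} are exactly those given by skeins in a pair of pants. It would be interesting to find a maximal commuting family among them, and to determine its spectrum.

\item \emph{The modular functor.} Skein algebras satisfy excision. One would like to derive from this the cutting and gluing isomorphisms constructed for $PGL_{n+1}$ in~\cite{SS25}.
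\end{itemize}

The plan of the paper is as follows. Sections~\ref{sec-cluster} and~\ref{sec-moduli} state the results on quantum cluster algebras and moduli spaces that we use. Section~\ref{sec-skein} introduces skein algebras and their corner subalgebras. In Section~\ref{sec-triangle} we treat the triangle, and in Section~\ref{sec-trace} we construct the quantum trace. Its kernel and image are found in Section~\ref{sec-image}. Section~\ref{sec-appl} contains the applications and a comparison with rank~1.

\section{Quantum cluster algebras}
\label{sec-cluster}

Throughout the paper $R=\C[[\hbar]]$, $K=\C((\hbar))$, and $q=e^\hbar$. Quantum tori and skein algebras are taken over $R$, and are not completed. We write $f^\cl$ for the reduction of $f$ modulo $\hbar$, and $f\doteq g$ if $f$ and $g$ differ by a unit of $R$.

\subsection{Seeds and mutations}

We follow~\cite{FG09}. A skew-symmetrizable seed consists of a lattice $\Lambda$ with a skew form, and a basis $\{e_k\}$ with multipliers, some of whose vectors are declared mutable and the rest frozen. Its quantum torus $\Tc$ has an $R$-basis $X_a$, $a\in\Lambda$, with $X_aX_b=q^{(a,b)}X_{a+b}$. By a \emph{monomial} we mean a unit of $R$ times some $X_a$.

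The mutation in a mutable direction $k$ consists of a change of basis of $\Lambda$ and an automorphism $\mu_k$ of the skew field of fractions of $\Tc$. The latter is conjugation by the quantum dilogarithm of $X_{e_k}$, and has the form
\beq
\label{eq-mut}
\mu_k(X_a)=X_a\prod_{j=1}^{|n_k(a)|}\big(1+q^{c_j}X_{e_k}\big)^{\operatorname{sgn}n_k(a)}.
\eeq
Here the $c_j$ are rational, and the integer $n_k(a)$ is a fixed nonzero multiple of $(a,e_k)$. Thus $\mu_k(X_a)\in\Tc$ if and only if $n_k(a)\ge0$.

\subsection{Universally Laurent elements}

The \emph{universally Laurent algebra} $\Lbb\subset\Tc$ consists of the elements which remain in the quantum torus after any sequence of mutations. The factors in~\eqref{eq-mut} are nonzero in the domain $\Tc/\hbar\Tc$. Hence $\Lbb$ is \emph{saturated} in $\Tc$: if $f\in\Tc$ and $\hbar f\in\Lbb$, then $f\in\Lbb$. An invertible element of $\Lbb$ is a monomial in every seed, and by~\eqref{eq-mut} it commutes with all mutable variables.

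\begin{theorem}[\cite{GS19}, building on~\cite{BZ05}]
\label{thm-laurent}
\leavevmode
\begin{enumerate}
\item If $f\in\Tc$ and $\mu_k(f)\in\Tc$ for every mutable $k$, then $f\in\Lbb$.
\item Suppose that a classical universally Laurent function equals $X_a^\cl$ in some seed. Then $X_a$ lies in $\Lbb$, and this element does not depend on the choice of such a seed. It is called the \emph{quantum lift} of the function.
\end{enumerate}
\end{theorem}

\section{Moduli spaces of local systems and the cluster realization of $U_q(\bgt)$}
\label{sec-moduli}

\subsection{The quantum group and its coordinate rings}
\label{subsec-qg}

Let $G$ be a simple complex group of adjoint type, with opposite Borel subgroups $B^\pm=TN^\pm$, simple roots $\alpha_i$, and root lattice $Q$. We put $\la^*=-w_0\la$, and use $*$ also for the corresponding diagram automorphism. We write $\mu\ge\nu$ for the dominance order, and $\hgt$ for the height function on $Q$.

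Let $U$ be the $\hbar$-adic Drinfeld--Jimbo quantum group of $\g$. Let $\Cc$ be the ribbon category of $U$-modules which are free of finite rank over $R$ and have weights in $Q$. Every object is a direct sum of highest weight modules $V_\la$. We write the braiding as $\sigma=\flip\circ\Rc$, and choose between the coproduct and its opposite so that $\Rc\in U(\bgt^-)\,\widehat\otimes\,U(\bgt^+)$. Thus, on a product of vectors of weights $\mu$ and $\nu$,
\beq
\label{eq-R}
\Rc^{-1}=q^{\epsilon(\mu,\nu)}+\big(\text{terms lowering the first weight and raising the second}\big)
\eeq
for a fixed sign $\epsilon$.

We shall use the \emph{half-twist}, see~\cite{ST09}. It is an invertible operator $w$ on every object of $\Cc$, commuting with morphisms, such that
\beq
\label{eq-w}
w_{V'\otimes V}=\sigma_{V,V'}\circ(w\otimes w)\circ\flip,\qquad w^2=\theta,
\eeq
where $\theta$ is the ribbon twist. It takes weight $\mu$ to weight $w_0\mu$, conjugates $U(\bgt^+)$ to $U(\bgt^-)$, and is $*$-invariant. At $\hbar=0$ it is the standard lift $\overline w_0\in G$ of $w_0$. The usual sign in $w^2=\theta$ is absent because all weights lie in $Q$.

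The quantized coordinate ring $\Oc=\bigoplus_\la V_\la\otimes V_\la^*$ is spanned by the functionals
$$
c(v,\xi)\colon\ u\longmapsto\big\langle v,\,uw^{-1}\xi\big\rangle,\qquad u\in U,\quad v\in V,\quad\xi\in V^*.
$$
It is a Hopf algebra, with product dual to the opposite coproduct of $U$. If $v$ and $\xi$ have weights $\mu$ and $\nu$, we say that $c(v,\xi)$ has weight $(\mu,\nu)$. Restriction to $U(\bgt^-)$ gives a Hopf algebra quotient
$$
\pi\colon\Oc\longra\Bc=\Oc/I,
$$
which quantizes the ring of functions on $B^-$. The ideal $I$ is stable under the action of $U(\bgt^-)$ on $v$, and of $U(\bgt^+)$ on $\xi$. Moreover,
\beq
\label{eq-triangular}
\text{an element of weight }(\mu,\nu)\text{ lies in }I\text{ unless }\mu\ge\nu^*.
\eeq

The weight components of $\Bc$ are free of finite rank. The component of weight $(\la,\la^*)$ is spanned by a group-like element $k^\la$. The component of weight $(\alpha_i,0)$ is spanned by an element $b_i$ with $\Delta(b_i)=b_i\otimes1+k^{\alpha_i}\otimes b_i$. These elements generate $\Bc\otimes K$, and identify it with $U_q(\bgt)$. We take $b_i^\cl$ to be the standard simple root coordinate, and require that $*$ permute the $b_i$. This fixes each $b_i$ up to a factor in $1+\hbar R$, which will be chosen in Section~\ref{sec-triangle}.

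For $V=V_\la$ we denote by $v^+,v^-\in V$ and $\xi^+,\xi^-\in V^*$ the highest and lowest weight vectors. Their weights are $\la,-\la^*$ and $\la^*,-\la$. As $\la$ varies,
\beq
\label{eq-span}
\Bc\text{ is spanned by the elements }k^\nu\pi\big(c(v^+,\xi)\big),\text{ and also by the elements }k^\nu\pi\big(c(v,\xi^-)\big).
\eeq
Modulo $\hbar$ this says that $\C[N^-]$ is the union of the duals of the irreducible modules. Over $R$ it follows by applying Nakayama's lemma to each weight component.

\subsection{Moduli spaces and their cluster structure}

A \emph{decorated surface} $\Sigma$ is a compact connected oriented surface with finitely many interior punctures and boundary \emph{special points}, at least two on each boundary circle. By a \emph{triangulation} we mean an ideal triangulation without self-folded triangles, and we assume that $\Sigma$ admits one. Any two triangulations are connected by flips through such triangulations~\cite{LF09}. When we cut a surface, all algebras are extended to disjoint unions by tensor product.

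The boundary intervals between consecutive special points are called \emph{gates}, and carry the boundary orientation. The \emph{first} gate of a special point $s$ is the one ending at $s$, and the \emph{second} gate is the one starting at $s$.

The moduli space $\Pc_\Sigma$ of~\cite{GS19} parametrizes $G$-local systems with an invariant flag at each puncture, a flag at each special point, and a \emph{pinning} $p_e$ at each gate $e$. The latter is a trivialization over $e$ in which the flags at the start and at the end of $e$ are $B^+$ and $B^-$. Forgetting the flags at the punctures gives the space $\Loc_\Sigma$. Two gates $e',e''$ are glued by imposing $p_{e''}=p_{e'}\overline w_0$. The torus $T$ acts on each pinning, and we write $\wt_ef\in Q$ for the weight of a homogeneous function $f$ at the gate $e$.

Suppose that $\Sigma$ is not a closed surface with one puncture. Then every puncture is the center of a once-punctured bigon formed by two triangles of some triangulation. Indeed, one can forget the puncture, triangulate, and insert the bigon along an edge. The two surfaces for which this is not possible, the once-punctured bigon and the thrice-punctured sphere, already consist of two such triangles.

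\begin{theorem}[\cite{GS19,She22a}]
\label{thm-GS}
The space $\Pc_\Sigma$ has a mapping class group equivariant cluster structure with the following properties.
\begin{enumerate}
\item Each gate $e$ carries frozen variables $X_{e,i}$, of weight $\pm\alpha_i$ at $e$ (with a fixed sign) and of weight zero at the other gates. Mutable variables have weight zero. A triangle has a seed for each choice of a corner and a reduced word for $w_0$. Its rotations and the automorphism $*$ act by cluster transformations.

\item A triangulation of $\Sigma$, with a seed for each triangle $t$, gives a seed of $\Sigma$ by amalgamation. Its quantum torus $\Tc_\Sigma\subset\bigotimes_t\Tc_t$ is spanned by the monomials whose weights on the two sides of each internal edge have the form $(\mu,\mu^*)$. A flip is realized by mutations inside its quadrilateral.

\item The Weyl group action on the flag at a puncture is realized, and thereby quantized, by mutations inside a once-punctured bigon around that puncture.

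\item The classical universally Laurent functions are the regular functions on $\Pc_\Sigma$. The $W^n$-invariant ones are the regular functions on $\Loc_\Sigma$.
\end{enumerate}
\end{theorem}

We denote the universally Laurent algebra by $\Lbb_\Sigma$, and its subalgebra of $W^n$-invariant elements by $\Lbb_\Sigma^{W^n}$. Mutations preserve weights, so both are graded by the weights at the gates.

\subsection{Corner homomorphisms}

Let $s$ be a special point with first gate $e$ and second gate $e'$. The flag at $s$ is $B^-$ in one pinning and $B^+$ in the other. Therefore
\beq
\label{eq-beta}
p_{e'}=p_e\,\beta_s\,\overline w_0\qquad\text{with}\qquad\beta_s\in B^-.
\eeq

\begin{theorem}[\cite{GS19}; see also~\cite{FG06b,SS19,Ip18}]
\label{thm-corner}
Let $D$ be a triangle, a quadrilateral, or a once-punctured bigon. The functions $k^\la(\beta_s)$ and $b_i(\beta_s)$ have quantum lifts $K_s^\la$ and $W_{s,i}$, and the assignment $k^\la\mapsto K_s^\la$, $b_i\mapsto W_{s,i}$ defines a homomorphism $\kappa_s\colon\Bc\otimes K\to\Lbb_D\otimes K$.
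\begin{enumerate}
\item Suppose that $D$ is triangulated. If $s$ is a corner of only one triangle, then $\kappa_s$ is the homomorphism of that triangle. If $s$ is divided into two consecutive corners $s',s''$, then $\kappa_s=(\kappa_{s'}\otimes\kappa_{s''})\Delta$.

\item In the seed of a triangle given by the corner $s$ and a reduced word $(i_1,\dots,i_N)$, the map $\kappa_s$ is Feigin's homomorphism: there are $q$-commuting monomials $t_1,\dots,t_N$, which quantize the factorization parameters of $\beta_s$, such that $W_{s,i}=\sum_{i_j=i}t_j$.
\end{enumerate}
\end{theorem}

The sign of the skew form on the seeds is a matter of orientation, and we fix it so that the theorem holds for our product on $\Bc$. Since quantum lifts are unique, $\kappa_s$ is fixed by the Weyl group when $D$ is the once-punctured bigon. For the same reason the maps $\kappa_s$ of a triangle are compatible with its rotations and with $*$.

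Feigin's homomorphism is given on an element $x$ of weight $(\mu,\nu)$ by the formula
\beq
\label{eq-feigin}
\kappa_s(x)=\sum_{m\in\Z_{\ge0}^N}u_{m,\nu}\;x\Big(F_{i_1}^{(m_1)}\cdots F_{i_N}^{(m_N)}\Big)\;t_1^{m_1}\cdots t_N^{m_N}\,K_s^{\nu^*},
\eeq
where the $F_i^{(m)}$ are divided powers and the $u_{m,\nu}$ are units of $R$, see~\cite{Ber96}. In particular, $\kappa_s$ maps $\Bc$ to $\Lbb_D$, and at $\hbar=0$ it is the pullback by $\beta_s$. The element $\kappa_s(x)$ has weights $\mu$ and $\nu$ at $e$ and $e'$, and weight zero elsewhere.

\section{Skein algebras}
\label{sec-skein}

\subsection{Stated skeins}

We use the stated skein algebras of~\cite{Le18,CL22,LS24}, in the form they take for a general ribbon category~\cite{BBJ18,Coo23,Hai22,BFR23}. The definition also applies to the unpunctured bigon.

\begin{defn}
A \emph{stated skein} is a $\Cc$-colored ribbon graph in $\Sigma\times(0,1)$ which avoids the punctures and may end on the gates at height $1/2$, together with a \emph{state} at each gate. The state is a vector in the tensor product of the colors of the ends, dualized according to their directions and taken in the order of the boundary orientation.

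The $R$-module $\Sc(\Sigma)$ is spanned by isotopy classes of stated skeins. The relations are linearity in the states, the relations of $\Cc$ inside any ball, and the rule that a coupon next to a gate may be absorbed by applying its morphism to the state. The product $xy$ is obtained by placing $x$ above $y$, with the ends of $x$ preceding those of $y$ on every gate.
\end{defn}

We normalize crossings as follows: if an earlier end passes over a later one next to a gate, then absorbing the crossing applies $\sigma$ to the state. A copy of $U$ acts on the states at each gate $e$. In particular, $\Sc(\Sigma)$ is graded by weights $\wt_e$.

Given a triangulation, a \emph{spin network} is a skein on the dual graph of the following form. The strand meeting an edge or gate $e$ is colored by some $V_{\la_e}$. Each triangle contains a coupon, labelled by an element of a fixed basis of invariant tensors. Each gate carries a state from a fixed weight basis.

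\begin{prop}[\cite{BBJ18,Coo23,Hai22,BFR23}]
\label{prop-skein}
\leavevmode
\begin{enumerate}
\item Spin networks form an $R$-basis of $\Sc(\Sigma)$. Evaluation of Wilson graphs identifies $\Sc(\Sigma)^\cl$ with the ring of functions on the moduli space of local systems trivialized at the gates.
\item Suppose that $\Sigma$, with its punctures and special points removed, retracts onto the union of its gates and $m$ disjoint arcs joining them. Then multiplying stated skeins supported on these arcs, in a fixed order, gives an isomorphism of $R$-modules $\big(\bigoplus_\la V_\la\otimes V_\la^*\big)^{\otimes m}\simeq\Sc(\Sigma)$.
\end{enumerate}
\end{prop}

\subsection{Cutting}

Let $\Sigma'$ be obtained by cutting $\Sigma$ along an ideal arc, which creates gates $e'$ and $e''$. Make a skein transverse to the arc, and let $V$ be the tensor product of the colors of the strands that cross it. Cut the skein, and put at $e',e''$ the states
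\beq
\label{eq-cut}
(1\otimes w)\,\Omega_V=\sum_av_a\otimes wv^a,
\eeq
where $\Omega_V=\sum_av_a\otimes v^a\in V\otimes V^*$ is the coevaluation. This is the splitting map of~\cite{Le18,CL22,LS24}, written for a general $\g$.

\begin{lemma}
\label{lem-cut}
Cutting is an algebra homomorphism $\Sc(\Sigma)\to\Sc(\Sigma')$, symmetric in $e'$ and $e''$. Cuts along disjoint arcs commute.
\end{lemma}

\begin{proof}
The element~\eqref{eq-cut} is natural in $V$, so coupons and crossings may be moved through the arc, and the map is well defined. When we cut a product $xy$, we may let the strands of $x$ precede those of $y$ at $e'$. They then follow those of $y$ at $e''$. The result differs from the product of the cut diagrams by one crossing at $e''$, and by the first identity in~\eqref{eq-w} this crossing is supplied by $w$.

Let $\Omega'\in V^*\otimes V$ be the coevaluation seen from the other side of the arc, so that $\sigma\Omega_V=(1\otimes\theta^{-1})\Omega'$. The half-twist fixes invariant vectors and commutes with $\sigma$. Hence~\eqref{eq-w} gives $\Omega_V=\flip(w\otimes w)\sigma\Omega_V=\flip(w\otimes w^{-1})\Omega'$. Since $w^2=\theta$ can be moved from one leg of an invariant tensor to the other, we get $(1\otimes w)\Omega_V=\flip(1\otimes w)\Omega'$. This is the required symmetry. The last assertion is clear.
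\end{proof}

The terms of~\eqref{eq-cut} have weights of the form $(\mu,\mu^*)$. At $\hbar=0$, cutting is the pullback by the gluing $p_{e''}=p_{e'}\overline w_0$.

\subsection{Corner arcs and the reduced algebra}

Let $s$ be a special point with first gate $e$ and second gate $e'$. Denote by $c_s(v,\xi)$ the short arc around $s$, with state $v\in V$ at $e$ and state $\xi\in V^*$ at $e'$. Absorbing one crossing gives
$$
c_s(v,\xi)\,c_s(v',\xi')=c_s\big(v\otimes v',\sigma(\xi\otimes\xi')\big).
$$
By~\eqref{eq-w} the same formula holds in $\Oc$, so we have an algebra homomorphism
$$
C_s\colon\Oc\longra\Sc(\Sigma),\qquad c(v,\xi)\longmapsto c_s(v,\xi).
$$
For the bigon it is an isomorphism. If an ideal arc with one end at $s$ divides this corner into $s'$ and $s''$, then cutting takes $C_s$ to $(C_{s'}\otimes C_{s''})\Delta$. Proposition~\ref{prop-skein} also shows that
\beq
\label{eq-generated}
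\text{the algebras of the quadrilateral and the once-punctured bigon are generated by corners.}
\eeq

\begin{defn}
\label{def-red}
The \emph{reduced skein algebra} $\Sred(\Sigma)$ is the quotient of $\Sc(\Sigma)$ by the ideal generated by $C_s(I)$ for all special points $s$.
\end{defn}

In any quotient in which $C_s(I)$ vanishes, we write $k_s^\la$ and $b_{s,i}$ for the images of $k^\la$ and $b_i$. For a homogeneous element $y$ of a skein algebra or a quantum torus, put
$$
\chi_s(\la,y)=\epsilon\,(\la^*,\wt_{e'}y)-\epsilon\,(\la,\wt_ey).
$$

\begin{lemma}
\label{lem-normal}
\leavevmode
\begin{enumerate}
\item We have $C_s(I)\,\Sc(\Sigma)=\Sc(\Sigma)\,C_s(I)$.
\item Modulo this ideal, $k_s^\la\,y=q^{\chi_s(\la,y)}\,y\,k_s^\la$ for every homogeneous $y$.
\item The element $D_\la=c(v^+,\xi^-)\in\Oc$ associated with $V_\la$ commutes with every homogeneous element of $\Oc$ up to a power of $q$.
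\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in C_s(\Oc)$ and $y\in\Sc(\Sigma)$. Draw $x$ so close to $s$ that it is disjoint from $y$. In this diagram the end of $x$ is the last one on $e$ and the first one on $e'$. The product $xy$ differs from the diagram by a crossing at $e$, and $yx$ differs from it by a crossing at $e'$. In both crossings the earlier end is on top. Denoting the product by $m$, we obtain
\beq
\label{eq-exchange}
m\big(\Rc_e^{-1}(x\otimes y)\big)=m\big(\Rc_{e'}^{-1}(y\otimes x)\big),
\eeq
where the subscript indicates the gate at which $\Rc$ acts. On the left $x$ is acted on by $U(\bgt^-)$ at $e$, and on the right by $U(\bgt^+)$ at $e'$. Both actions preserve $C_s(I)$, and $\Rc$ is invertible, which proves~(1).

If $x$ has weight $(\la,\la^*)$, then lowering its first weight or raising its second puts it into $C_s(I)$, by~\eqref{eq-triangular}. So only the leading term of~\eqref{eq-R} contributes to~\eqref{eq-exchange}, which gives~(2). For~(3), apply~\eqref{eq-exchange} in the bigon with $y=D_\la$. The state of $y$ cannot be raised at $e$ or lowered at $e'$, so again only the leading term contributes.
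\end{proof}

\section{The triangle}
\label{sec-triangle}

Let $t$ be a triangle with corners $0,1,2$ in the order of the boundary orientation. The second gate of each corner is the first gate of the next one. Our goal in this section is the following theorem.

\begin{theorem}
\label{thm-triangle}
For a suitable normalization of the generators $b_i\in\Bc$, there is a weight-preserving homomorphism $\phi\colon\Sc(t)\to\Lbb_t$ such that
$$
\phi\circ C_s=\kappa_s\circ\pi\qquad\text{for}\qquad s=0,1,2.
$$
\end{theorem}

Corners generate $\Sc(t)$, so such a homomorphism is unique and commutes with rotations. At $\hbar=0$ it is the evaluation of Wilson graphs.

\subsection{Gauss decomposition}

The calculation below is a skein version of the twist of~\cite{BFZ96,KO21}. Let $\Hc$ be the quotient of $\Sc(t)$ by the ideal generated by $C_0(I)$ and $C_2(I)$. By Proposition~\ref{prop-skein}, multiplication identifies $\Sc(t)$ with $C_2(\Oc)\otimes C_0(\Oc)$. By Lemma~\ref{lem-normal}, the ideal corresponds to $I\otimes\Oc+\Oc\otimes I$. Hence
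$$
\Hc\simeq\Bc\otimes\Bc\quad\text{as an $R$-module},\qquad\Hc^\cl=\C[B^-\times B^-].
$$

Push an arc around the corner 1 to the opposite gate, and absorb the resulting cap. We get
$$
c_1(v,\xi)=\sum_ac_2(\xi,u_a)\,c_0(u^a,v),
$$
where $\sum_au_a\otimes u^a$ is the coevaluation of $V=V_\la$. Let $u^a$ have weight $\gamma$. By~\eqref{eq-triangular}, the corresponding term vanishes in $\Hc$ unless $\gamma\ge(\wt v)^*$ and $\gamma\ge-(\wt\xi)^*$. If $v=v^+$ or $\xi=\xi^-$, this forces $\gamma=\la^*$. Therefore in $\Hc$ we have
\beq
\label{eq-gauss}
c_1(v^+,\xi)\doteq c_2(\xi,v^-)\,k_0^{\la^*},\qquad
c_1(v,\xi^-)\doteq k_2^{-\la}\,c_0(\xi^+,v),\qquad
C_1(D_\la)\doteq k_2^{-\la}k_0^{\la^*}.
\eeq

By Lemma~\ref{lem-normal}, we may localize $\Oc$ at all the elements $D_\la$. Let $\Hc'$ be the crossed product of this localization with the group $Q=\{z^\la\}$, where
\beq
\label{eq-crossed}
z^\la\,x=q^{\epsilon(\la^*,\mu)}\,x\,z^\la\qquad\text{for $x$ of weight }(\mu,\nu).
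\eeq

\begin{prop}
\label{prop-gauss}
The map $C_1$ and the assignment $z^\la\mapsto k_0^\la$ define an isomorphism $\Hc'\simeq\Hc$.
\end{prop}

\begin{proof}
The elements $C_1(D_\la)$ are invertible by~\eqref{eq-gauss}, and~\eqref{eq-crossed} holds in $\Hc$ by Lemma~\ref{lem-normal}. So the homomorphism exists. By~\eqref{eq-gauss} its image contains all $k_0^\la$ and $k_2^\la$, and then all $c_2(\xi,v^-)$ and $c_0(\xi^+,v)$. It is therefore surjective by~\eqref{eq-span}.

At $\hbar=0$, the three corner holonomies defined as in~\eqref{eq-beta} satisfy $\beta_0\overline w_0\beta_1\overline w_0\beta_2\overline w_0=1$, that is,
$$
\beta_1\overline w_0=\big(\overline w_0\beta_0^{-1}\overline w_0\big)\,\beta_2^{-1}\in B^+B^-.
$$
Our homomorphism reduces to the pullback by the map $B^-\times B^-\to G\times T$ which takes $(\beta_0,\beta_2)$ to $\beta_1$ and the torus part of $\beta_0$. This map is an open embedding, by the uniqueness of the Gauss decomposition. So the homomorphism is injective modulo $\hbar$. The module $\Hc$ is torsion-free. Also $\bigcap_j\hbar^j\Hc'=0$, because $\Oc$ is free and the $D_\la$ are nonzero in the domain $\Oc^\cl$. Injectivity follows.
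\end{proof}

\subsection{Two properties of the corner homomorphisms}

\begin{lemma}
\label{lem-K}
For every homogeneous $f\in\Tc_t$ we have $K_s^\la f=q^{\chi_s(\la,f)}fK_s^\la$.
\end{lemma}

\begin{proof}
The element $K_s^\la$ is invertible in $\Lbb_t$, so it is a monomial commuting with the mutable variables. Glue a second triangle to the gate opposite to $s$. By Theorem~\ref{thm-corner}, the element $K_s^\la\otimes1$ is invertible in the algebra of the quadrilateral, where the variables on the diagonal are mutable. Hence $K_s^\la$ commutes with the frozen variables of the opposite gate as well.

It follows that the exponent with which $K_s^\la$ commutes with a monomial is a linear function of its weights at the two gates of $s$. This function equals $\chi_s(\la,\cdot)$ on $\kappa_s(\Bc)$, by Lemma~\ref{lem-normal} applied to the bigon. The weights $(\alpha_i,0)$ and $(\alpha_i,\alpha_i^*)$ of $W_{s,i}$ and $K_s^{\alpha_i}$ span $Q\oplus Q$, so the two functions coincide.
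\end{proof}

\begin{lemma}
\label{lem-monomial}
In the seed given by the corner $s$ and a reduced word $(i_1,\dots,i_N)$, the element $\kappa_s\pi(D_\la)$ is a monomial. If $\la$ is strictly dominant, so are the images of
$$
c\big(F_{i_1}v^+,\,\xi^-\big)\qquad\text{and}\qquad c\big(v^+,\,wF_{i_N}\xi^+\big).
$$
\end{lemma}

\begin{proof}
We have $w^{-1}\xi^-\doteq\xi^+$. We claim that
\beq
\label{eq-path}
\big\langle v^+,\,F_{i_1}^{(m_1)}\cdots F_{i_N}^{(m_N)}\xi^+\big\rangle
\eeq
is nonzero for exactly one $m$, and is then a unit. Put $\gamma_j=s_{i_j}\cdots s_{i_N}\la^*$, $\gamma_{N+1}=\la^*$, and $\eta_j=F_{i_j}^{(m_j)}\cdots F_{i_N}^{(m_N)}\xi^+$. The vector $\eta_j$ lies in the Demazure module generated over $U(\bgt^+)$ by the extremal vector of weight $\gamma_j$. So its weight is at least $\gamma_j$.

If~\eqref{eq-path} is nonzero, then $\eta_1$ has weight $\gamma_1$. Suppose that $\eta_j$ has weight $\gamma_j$. Then the weight of $\eta_{j+1}$ lies on the $\alpha_{i_j}$-string through $\gamma_j$, whose top is $\gamma_{j+1}$. Being at least $\gamma_{j+1}$, it equals $\gamma_{j+1}$. Thus $m$ is determined, and for this $m$ each $\eta_j$ generates an extremal weight space. This proves the claim, and with~\eqref{eq-feigin} the first assertion.

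If $\la$ is strictly dominant, all entries of this $m$ are positive. The coefficients in~\eqref{eq-feigin} of the other two elements are, up to units, the numbers~\eqref{eq-path} with $m_1$ or $m_N$ increased by one. So again exactly one term is present.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-triangle}}

We first construct $\phi$ up to scalars. By Lemma~\ref{lem-monomial}, $\kappa_1\pi(D_\la)$ is a monomial. Its exponent can be read off at $\hbar=0$ from~\eqref{eq-gauss}, which gives $\kappa_1\pi(D_\la)\doteq K_2^{-\la}K_0^{\la^*}$. This element is invertible in $\Lbb_t$. By Lemma~\ref{lem-K}, the elements $K_0^\la$ satisfy~\eqref{eq-crossed}. Proposition~\ref{prop-gauss} now gives a weight-preserving homomorphism
$$
\phi_0\colon\Sc(t)\longra\Hc\longra\Lbb_t,\qquad\phi_0\circ C_1=\kappa_1\circ\pi,\qquad\phi_0(k_0^\la)=K_0^\la.
$$
It vanishes on all three $C_s(I)$. At $\hbar=0$ it is the evaluation of Wilson graphs, since this holds on the generators of $\Hc'$.

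By~\eqref{eq-gauss}, $\phi_0(k_2^\la)\doteq K_2^\la$. Now fix $i$ and a strictly dominant $\la$. If $\xi\in V_\la^*$ generates the weight space of weight $-\la+\alpha_i$, then $c_2(\xi,v^-)\doteq b_{2,i}k_2^{-\la}$. Choose a reduced word ending in the letter $i^*$, so that $\xi\doteq wF_{i_N}\xi^+$. By~\eqref{eq-gauss} and Lemma~\ref{lem-monomial}, $\phi_0(b_{2,i})$ is a monomial in the seed given by this word and the corner~1. Its classical limit is $b_i(\beta_2)$. By Theorem~\ref{thm-laurent}(2), it is a scalar multiple of the quantum lift $W_{2,i}$. The same argument, with the second formula in~\eqref{eq-gauss} and a word starting in $i^*$, applies to $b_{0,i}$.

Let $\Phi$ be the set of homomorphisms $\phi\colon\Sred(t)\to\Lbb_t$ such that
$$
\phi(k_s^\la)\in(1+\hbar R)\,K_s^\la\qquad\text{and}\qquad\phi(b_{s,i})\in(1+\hbar R)\,W_{s,i}
$$
for all $s$, $\la$, and $i$. We have shown that $\phi_0\in\Phi$. Put $\mathbb T=\operatorname{Hom}(Q,1+\hbar R)$. The group $\mathbb T^3$ acts on $\Phi$ through the grading by weights at the three gates. By Proposition~\ref{prop-gauss}, an element of $\Phi$ is determined by its values on $b_{1,i}$, $k_1^{\alpha_i}$, and $k_0^{\alpha_i}$. The weights of these elements form a basis of $Q^3$. Hence $\mathbb T^3$ acts on $\Phi$ simply transitively.

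The logarithm identifies $\mathbb T^3$ with a complex vector space, so $\Phi$ is an affine space. The rotations of $t$ and the automorphism $*$ act on both $\Sred(t)$ and $\Lbb_t$. They generate a finite group, which acts on $\Phi$ by conjugation, and this action is affine. It therefore has a fixed point $\phi$, the barycenter of any orbit. For this homomorphism
$$
\phi(k_s^\la)=\zeta(\la)\,K_s^\la\qquad\text{and}\qquad\phi(b_{s,i})=a_i\,W_{s,i},
$$
where $\zeta\in\mathbb T$ and $a_i\in1+\hbar R$ do not depend on $s$ and are $*$-invariant. The element $k_s^\la$ has weights $\la$ and $\la^*$, so acting by $(\zeta^{-1/2},\zeta^{-1/2},\zeta^{-1/2})\in\mathbb T^3$ gives a fixed point with $\zeta=1$. Finally, we replace the generators $b_i$ of $\Bc$ by $a_i^{-1}b_i$, with the $a_i$ of this new fixed point. Then $\phi\circ C_s$ and $\kappa_s\circ\pi$ agree on the generators of $\Bc\otimes K$, and the Theorem is proved. \qed

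\section{Construction of the quantum trace}
\label{sec-trace}

From now on the $b_i$ are normalized as in Theorem~\ref{thm-triangle}. Given a triangulation of $\Sigma$, we cut along all internal edges and apply $\phi$ in each triangle:
$$
\Tr\colon\ \Sc(\Sigma)\longra\bigotimes_t\Sc(t)\longra\bigotimes_t\Lbb_t.
$$
The weights on the two sides of an internal edge have the form $(\mu,\mu^*)$. Hence $\Tr$ takes values in $\Tc_\Sigma$, for any choice of seeds in the triangles. At $\hbar=0$ it is the evaluation of Wilson graphs on $\Pc_\Sigma$.

\begin{lemma}
\label{lem-local}
Let $D$ be a triangulated quadrilateral or once-punctured bigon. Then $\Tr\circ C_s=\kappa_s\circ\pi$ for all $s$. Consequently, $\Tr$ takes values in $\Lbb_D$. For the quadrilateral it does not depend on the diagonal, and for the once-punctured bigon its image is fixed by $W$.
\end{lemma}

\begin{proof}
Both $C_s$ and $\kappa_s$ are obtained from the corners of the two triangles by the same rule, namely by the coproduct if $s$ is divided. So the first assertion follows from Theorem~\ref{thm-triangle}. The remaining assertions hold on corners, because the $\kappa_s$ are defined by quantum lifts. By~\eqref{eq-generated} they hold on all of $\Sc(D)$.
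\end{proof}

\begin{theorem}
\label{thm-trace}
Let $\Sigma$ be a decorated surface.
\begin{enumerate}
\item The homomorphism $\Tr$ takes values in $\Lbb_\Sigma$ and does not depend on the triangulation. In particular, it is mapping class group equivariant.
\item Unless $\Sigma$ is a closed surface with one puncture, the image of $\Tr$ is fixed by $W^n$.
\item The homomorphism $\Tr$ factors through $\Sred(\Sigma)$. The invertible elements $K_s^\la=\Tr(k_s^\la)$ satisfy $K_s^\la f=q^{\chi_s(\la,f)}fK_s^\la$ for every homogeneous $f$, in every seed.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $e$ be an internal edge. It borders two distinct triangles. Cutting along all other internal edges, we obtain a quadrilateral $D$ with diagonal $e$ and a collection of triangles. By Lemmas~\ref{lem-cut} and~\ref{lem-local}, the map $\Tr$ factors as
\beq
\label{eq-factor}
\Sc(\Sigma)\longra\Sc(D)\otimes\bigotimes_{t\not\subset D}\Sc(t)\longra\Lbb_D\otimes\bigotimes_{t\not\subset D}\Lbb_t.
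\eeq
So $\Tr(x)$ remains a Laurent polynomial after a mutation at a vertex on $e$. The same is true for a vertex inside a triangle. Mutations preserve weights, so the result lies in $\Tc_\Sigma$. By Theorem~\ref{thm-laurent}(1), $\Tr(x)\in\Lbb_\Sigma$. The map~\eqref{eq-factor} does not depend on the diagonal of $D$, so $\Tr$ is invariant under flips. This proves~(1).

For~(2), fix a puncture, and choose a triangulation in which it is the center of a once-punctured bigon $D$. Then $\Tr$ factors as in~\eqref{eq-factor}, and we apply Lemma~\ref{lem-local} and Theorem~\ref{thm-GS}(3).

For~(3), fix $s$, and suppose first that $\Sigma$ is not the once-punctured bigon. Then there is a triangulation in which both gates of $s$ belong to one triangle. Indeed, the surface left after cutting off this triangle is not a once-punctured monogon, so it is either empty or can be triangulated~\cite{FST08}. In this triangulation the claims follow from Theorem~\ref{thm-triangle} and Lemma~\ref{lem-K}. For the once-punctured bigon we use Lemma~\ref{lem-local}. Here $K_s^\la=K_{s'}^\la\otimes K_{s''}^\la$, and in the sum $\chi_{s'}+\chi_{s''}$ the contributions of the internal edge cancel. In both cases conjugation by $K_s^\la$ is given by the grading, so the formula holds in every seed.
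\end{proof}

\section{The kernel and the image of the quantum trace}
\label{sec-image}

\subsection{Highest weight skeins}

Let $\Ac\subset\Sc(\Sigma)$ be the subalgebra of elements annihilated by all $E_i$ at every gate; compare~\cite{JLSS21,LY23}. It has a basis of spin networks with highest weight states. Let $\Yc$ be the moduli space of local systems on $\Sigma$ with a \emph{decorated flag}, that is, a reduction to $N^+$, at each special point. No genericity is imposed on these flags. A highest weight state depends on the trivialization at its gate only through the decorated flag it defines, which we place at the start of the gate. Thus
\beq
\label{eq-Y}
\Ac^\cl=\C[\Yc].
\eeq

Fix a triangulation and a seed. The \emph{degree} of a monomial in $\Tc_\Sigma$ is the sum over the internal edges of the height of its weight on either side. The degree of a Laurent polynomial is the largest degree of its terms. The degree of a spin network is $\sum_e\hgt(\la_e)$, again summed over the internal edges. Given weights $\mu=(\mu_e)$ at the gates, let $\Ac_{\mu,d}\subset\Ac$ be the span of the spin networks of weight $\mu$ and degree at most $d$. It has finite rank. The next lemma extends the leading term argument of~\cite{BW11}.

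\begin{lemma}
\label{lem-leading}
\leavevmode
\begin{enumerate}
\item The elements of $\Tr(\Ac_{\mu,d})$ have degree at most $d$.
\item The map $\Tr$ is injective on $\Ac$, and remains so modulo $\hbar$.
\item A function of weight $\mu$ in $\Ac^\cl$ whose Laurent expansion has degree at most $d$ lies in $\Ac_{\mu,d}^\cl$.
\end{enumerate}
\end{lemma}

\begin{proof}
When a spin network of degree $d$ is cut, the weights on an internal edge $e$ are weights of $V_{\la_e}$. This gives~(1). The component of degree exactly $d$ comes from the single term of each sum~\eqref{eq-cut} in which $v_a$, and hence also $wv^a$, is a highest weight vector.

At $\hbar=0$ this component is, up to a nonzero constant, the tensor product over all triangles of the functions
$$
J\big(p_0v_0^+,\,p_1v_1^+,\,p_2v_2^+\big).
$$
Here $J$ is the invariant tensor of the coupon, the $p_j$ are the three pinnings, and the $v_j^+$ are the highest weight vectors of the three colors. The three decorated flags defined by the $p_j$ lie at the three different corners, and range over a dense subset of $(G/N^+)^3$. The orbit of a highest weight vector spans its module, so the function determines $J$. Its weights determine the colors. Therefore the top components of the spin networks of degree $d$ are linearly independent modulo $\hbar$. This gives~(2) and~(3).
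\end{proof}

\begin{prop}
\label{prop-inj}
The homomorphism $\Tr\colon\Sred(\Sigma)\to\Lbb_\Sigma$ is injective.
\end{prop}

\begin{proof}
By Lemma~\ref{lem-leading}, it suffices to show that any $x\in\Sred(\Sigma)$ can be brought into the image of $\Ac$ by multiplying it by invertible elements $k_s^\la$. We treat the gates one at a time. Let $e$ be the first gate of $s$, and let $x(v)$ be a skein whose state at $e$ is a weight vector $v\in V$. For all sufficiently dominant $\la$, the module $V\otimes V_\la$ contains a vector annihilated by all $E_i$ of the form
$$
v\otimes v^+ +\sum_jv_j\otimes u_j,\qquad\wt u_j<\la.
$$
This vector is the state at $e$ of the skein
$$
x(v)\,c_s(v^+,\xi^+)+\sum_jx(v_j)\,c_s(u_j,\xi^+).
$$
By~\eqref{eq-triangular} the sum over $j$ vanishes in $\Sred(\Sigma)$, while $c_s(v^+,\xi^+)\doteq k_s^\la$. At the second gate of $s$ the state has been tensored with $\xi^+$. So if it was annihilated by the $E_i$ before, it still is. After all gates have been treated we arrive in $\Ac$.
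\end{proof}

\subsection{Attaching triangles to the gates}

Let $\Sigma^+$ be obtained from $\Sigma$ by gluing a triangle $t_e$ to each gate $e$. If $\Sigma$ has no boundary then $\Sigma^+=\Sigma$, and this subsection can be skipped. Consider the corner of $t_e$ at the start of $e$. Its first gate is the one glued to $e$, and we denote its second gate by $e^+$. We write $K_e^\la\in\Lbb_{t_e}$ for the image of $k^\la$ at this corner. For $f\in\Tc_\Sigma$ of weight $\mu$, put
$$
f^+=f\otimes\bigotimes_eK_e^{\mu_e^*}\ \in\ \Tc_{\Sigma^+}.
$$
The map $f\mapsto f^+$ is multiplicative.

\begin{lemma}
\label{lem-plus}
\leavevmode
\begin{enumerate}
\item If $f\in\Tr(\Ac)$ is homogeneous, then $f^+\in\Lbb_{\Sigma^+}$.
\item Let $g=\prod_sK_s^{2\rho}$, where $2\rho$ is the sum of the positive roots. For every homogeneous $f\in\Lbb_\Sigma$ and all large $m$, we have $(fg^m)^+\in\Lbb_{\Sigma^+}$.
\end{enumerate}
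\end{lemma}

\begin{proof}
Let $x\in\Ac$ be a spin network. Prolong its strand at each gate $e$ around the above corner of $t_e$ to the gate $e^+$, keeping the highest weight state. Call the result $x^+$. When we cut $x^+$ along $e$, the corner arc has states $wv^a$ and $v^+$. By~\eqref{eq-triangular} it contributes only when $v_a$ is the highest weight vector. Hence $\Tr(x^+)\doteq\Tr(x)^+$, and~(1) follows from Theorem~\ref{thm-trace} for $\Sigma^+$.

For~(2) we use Theorem~\ref{thm-laurent}(1). The element $(fg^m)^+$ remains Laurent after a mutation inside $\Sigma$ or inside some $t_e$. The other mutable vertices are those obtained from the frozen variables $X_{e,i}$. Let $k$ be one of them.

The element $g$ lies in $\Tr(\Ac)$, so the monomial $g^+$ satisfies $n_k(g^+)\ge0$ by~(1). Let us commute $g^+$ with the variable at $k$, using Lemma~\ref{lem-K} and Theorem~\ref{thm-trace}(3). The gate $e$ is the first gate of one special point and the second gate of another. Since $\rho^*=\rho$, these two factors of $g$ contribute opposite exponents. We have $\wt_eg=4\rho$, and the factor $K_e^{4\rho}$ contributes $\pm(4\rho,\alpha_i)\ne0$. Therefore $n_k(g^+)>0$. For large $m$, every monomial of $f^+(g^+)^m$ then has $n_k\ge0$, and so remains Laurent after the mutation at $k$.
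\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}

By Theorem~\ref{thm-trace} and Proposition~\ref{prop-inj}, it remains to show that every homogeneous element of $\Lbb_\Sigma^{W^n}$ lies in the image of $\Tr$. The element $g$ and its inverse lie in this image. By Lemma~\ref{lem-plus}(2), it therefore suffices to consider the $R$-modules
$$
M=\big\{f\in\Lbb_\Sigma^{W^n}\ \big|\ \wt f=\mu,\quad\deg f\le d,\quad f^+\in\Lbb_{\Sigma^+}\big\}.
$$
Put $M'=\Tr(\Ac_{\mu,d})$. Then $M'\subset M$, by Lemmas~\ref{lem-leading}(1) and~\ref{lem-plus}(1). We shall prove that $M=M'$.

Let $f\in M$. By Theorem~\ref{thm-GS}(4), $f^\cl$ is a regular function on $\Loc_\Sigma$, and $(f^+)^\cl$ is a regular function on $\Loc_{\Sigma^+}$. A pinning is the same as a generic pair consisting of a decorated flag at the start of its gate and a flag at the end. So $\Loc_\Sigma$ is open in $\Yc$, and $f^\cl$ is a rational function on $\Yc$.

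Consider the map $\Loc_{\Sigma^+}\to\Yc$ which keeps the local system and the decorated flags defined by the pinnings at the gates $e^+$. It is smooth. It is surjective, since the flag at the new vertex of $t_e$ can always be chosen generic to the flags at the two ends of $e$. We claim that $(f^+)^\cl$ is the pullback of $f^\cl$. Indeed, $(f^+)^\cl$ does not depend on the auxiliary pinnings along which the triangles are glued. We may choose the pinning at $e$ to define the same decorated flag as the one at $e^+$, and then all the functions $(K_e^\la)^\cl$ equal~1.

A rational function whose pullback by a smooth surjection is regular is itself regular. By~\eqref{eq-Y} we get $f^\cl\in\Ac^\cl$, and by Lemma~\ref{lem-leading}(3) we get $f^\cl\in\Ac_{\mu,d}^\cl$. Thus $f$ is congruent modulo $\hbar\Tc_\Sigma$ to an element of $M'$. The module $M$ is saturated in $\Tc_\Sigma$, so $M=M'+\hbar M$. Iterating, we find
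$$
M\subset M'+\hbar^j\Tc_\Sigma\qquad\text{for all}\quad j\ge1.
$$
Now $M'$ has finite rank, and it is saturated in $\Tc_\Sigma$ by Lemma~\ref{lem-leading}(2). Hence $\Tc_\Sigma/M'$ is a free $R$-module, and has no nonzero element divisible by all powers of $\hbar$. We conclude that $M=M'$. \qed

\begin{remark}
\label{rmk-q}
All our constructions are defined over $\mathbb Q(q^{1/D})$ for a suitable integer $D$, except for the extraction of finitely many roots at the end of the proof of Theorem~\ref{thm-triangle}. So $\Tr$ is defined over a finite extension of this field. Its kernel and image are compatible with extension of scalars. After embedding that extension into $\C$, we obtain Theorem~\ref{thm-main} for any transcendental complex number $q$. This includes almost all of the values $|q|=1$ at which positive representations are defined.
\end{remark}

\section{Applications and comparison with the results in rank 1}
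\label{sec-appl}

\subsection{Applications}

Let $\mathfrak D$ be the Drinfeld double of $U_q(\bgt)$ over $K$, and let $\odot$ be the once-punctured bigon. The two corner homomorphisms of $\odot$ combine into an embedding $\mathfrak D\to\Lbb_\odot\otimes K$. This is the cluster realization of the quantum group~\cite{SS19,Ip18,GS19}.

\begin{cor}
For every simple Lie algebra $\g$, the cluster realization is an isomorphism $\mathfrak D\simeq\Lbb_\odot^W\otimes K$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm-main}, \eqref{eq-generated}, and Lemma~\ref{lem-local}, the algebra $\Lbb_\odot^W$ is generated by the images of the two homomorphisms $\kappa_s$.
\end{proof}

In the simply-laced types this is a theorem of Shen~\cite{She22b}, who also treats integral forms.

\begin{cor}
Let $\Sigma'$ be a decorated surface obtained from $\Sigma$ by filling one of its $n$ punctures, and suppose that $\Sigma'$ is not a closed surface with one puncture. Then there is a surjective homomorphism $\Lbb_\Sigma^{W^n}\to\Lbb_{\Sigma'}^{W^{n-1}}$, equivariant for the mapping classes that fix the filled puncture. At $q=1$ it is the restriction to local systems with trivial monodromy around that puncture.
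\end{cor}

\begin{proof}
The inclusion of surfaces induces a homomorphism $\Sred(\Sigma)\to\Sred(\Sigma')$. It is surjective, since any ribbon graph can be moved off the filled point. Now apply Theorem~\ref{thm-main} to both surfaces.
\end{proof}

Let $\g$ be simply-laced. Outside the few exceptional cases listed in~\cite{GS19}, both $W^n$ and the Donaldson--Thomas transformation act on $\Pc_\Sigma$ by cluster transformations. The quantum theta functions of~\cite{DM21} then form a basis of $\Lbb_\Sigma$. This basis is permuted by cluster automorphisms. Its structure constants, and the coefficients of its elements in every seed, lie in $\Z_{\ge0}[q^{\pm1/2}]$.

\begin{cor}
In this situation $\Sred(\Sigma)$ has a basis which is permuted by the mapping class group and has structure constants in $\Z_{\ge0}[q^{\pm1/2}]$. The quantum traces of its elements have positive coefficients in every seed.
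\end{cor}

\begin{proof}
We argue as in~\cite{She22b}. The sums of theta functions over $W^n$-orbits form a basis of $\Lbb_\Sigma^{W^n}$. A product of two such sums is an invariant positive combination of theta functions, and hence a positive combination of orbit sums. The mapping class group normalizes $W^n$, so it permutes the orbit sums. It remains to apply $\Tr^{-1}$.
\end{proof}

\subsection{The case $G=PGL_2$}

Let us finally see what the construction becomes in rank~1. The seed of a triangle consists of three frozen variables, one for each gate. At a corner with gates $e$ and $e'$ we have $W_s=X_e$ and $K_s^\alpha=[X_eX_{e'}]$, up to the convention of inverting all variables, where the brackets denote Weyl ordering. If we allow the two-dimensional representation and square roots of the variables, the corner arc becomes
$$
\begin{pmatrix}
\big[X_e^{1/2}X_{e'}^{1/2}\big]&\big[X_e^{1/2}X_{e'}^{-1/2}\big]\\[4pt]
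0&\big[X_e^{-1/2}X_{e'}^{-1/2}\big]
\end{pmatrix}
$$
in suitably normalized weight bases. This is the matrix used by Bonahon and Wong~\cite{BW11}. The ideal $I$ is generated by the vanishing entry, which is the bad arc of~\cite{CL22}.

Here every entry is a monomial in the one seed of the triangle, and Theorem~\ref{thm-triangle} can be checked by hand. In higher rank this role is played by Lemma~\ref{lem-monomial}: for each Chevalley generator, the entry that determines it is a monomial in a seed chosen for that generator.

\end{document}
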